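# The Bruno condition in higher dimensions: a sharp extension of Yoccoz's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruno's condition $\sum b_\nu<\infty$ is sufficient for the local analytic linearization of flows on $\mathbb T^d$, and Yoccoz proved it necessary for $d=2$. We prove that $\sum b_\nu^{d/2}<\infty$ is necessary in every dimension, and that the exponent $d/2$ is optimal. For frequencies with isolated resonances we give a necessary and sufficient condition. We also show that Bruno's condition is not necessary in Kolmogorov's theorem for $d\ge3$, nor in Siegel's theorem in $\mathbb C^n$ for $n\ge2$.

## 1. Introduction

Let $\omega\in\mathbb R^d$, $d\ge2$, have rationally independent components. Norms of vectors are Euclidean. For $k\in\mathbb Z^d\setminus\{0\}$ put
$$B(k)=-\log|k\cdot\omega|,\qquad b_\nu=2^{-\nu}\max\Big(0,\max_{0<|k|\le2^\nu}B(k)\Big).$$
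*Bruno's condition* is $\sum b_\nu<\infty$.

Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, and let $\|\cdot\|_s$ be the sup norm on the strip $|\operatorname{Im}z|<s$. The *rotation set* of a vector field $X$ consists of the vectors $\int X\,d\mu$, where $\mu$ is an invariant probability measure. It is preserved by smooth conjugacies homotopic to the identity.

Call $\omega$ **linearizing** if for all $0<s'<s$ and $\varepsilon'>0$ there is $\varepsilon>0$ with the following property. If $X$ is real-analytic, $\|X-\omega\|_s<\varepsilon$, and $\omega$ is in the rotation set of $X$, then $\Phi^*X=\omega$ for an analytic diffeomorphism $\Phi$ with $\|\Phi-\mathrm{id}\|_{s'}<\varepsilon'$.

Say that **Kolmogorov's theorem holds for $\omega$** if the following is true. Let $H_0(I)$ be real-analytic and bounded on the complex ball $|I|<s$, with $\nabla H_0(0)=\omega$ and $D^2H_0(0)$ invertible. Then every real-analytic Hamiltonian close enough to $H_0$ on $\{|\operatorname{Im}\theta|<s,\ |I|<s\}$ has an analytic quasi-periodic invariant torus of frequency $\omega$.

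### Previous results

- Bruno's condition is sufficient for both problems, by work of Rüssmann; see [R, P2], and [C] for a recent quantitative version.
- For $d=2$ it is necessary for linearization, by Yoccoz [Y2]. Bounemoura [B1] proved its optimality for twist maps.
- For $d\ge3$, the only general necessary condition I know of is $b_\nu\to0$, which comes from the linear cohomological equation [B2, §3.1]. Bounemoura [B2] records the necessity of Bruno's condition as unknown, and reports Yoccoz's opinion that it is not necessary.
- Argentieri and Corsi [AC] announced a sufficient condition weaker than Bruno's for diffeomorphisms of tori. The 2026 paper [C] describes the optimal condition for $d\ge3$ as largely open.
- For holomorphic germs in $\mathbb C^n$ with diagonal nonresonant linear part, the analogous condition is sufficient [Br]. It is necessary for $n=1$ [Y1]. Its necessity for $n\ge2$ is an open problem in Abate's list [A, §3.7].

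### New results

**Theorem A.**

(a) Suppose $\sum b_\nu^{d/2}=\infty$. For all $s,\varepsilon>0$ there is a real-analytic field $X$, with $\|X-\omega\|_s<\varepsilon$ and rotation set $\{\omega\}$, that is not analytically conjugate to a constant field.

(b) For every $d\ge3$ there is a linearizing $\omega$ such that $\sum b_\nu^r=\infty$ for all $0<r<d/2$. In particular, $\omega$ violates Bruno's condition. Kolmogorov's theorem also holds for this $\omega$.

What matters is the direction of the small divisors as well as their size. A *body* is a nonempty compact convex set $K=-K\subset\mathbb R^d$, possibly with empty interior. Its support function is $h_K(k)=\max_{y\in K}k\cdot y$. Let $\mathbb B$ be the closed unit ball, and put
$$T_j=(3/2)^j,\qquad \mathcal R_j=\{k\ne0:B(k)>T_j\}.$$

**Condition (D).** For every $R>0$ there are $j_0$ and bodies $R\mathbb B\supset K_{j_0}\supset K_{j_0+1}\supset\cdots$ with
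$$h_{K_j}(k)-h_{K_{j+1}}(k)\ge T_j\qquad(k\in\mathcal R_j,\ j\ge j_0).$$

Bruno's condition implies (D), with balls as bodies. Indeed, if $Q_j=\min_{\mathcal R_j}|k|$, then grouping the $Q_j$ dyadically gives $\sum T_j/Q_j\le6\sum b_\nu$.

Call $k$ a *strong resonance* if $B(k)\ge|k|^{1/2}$. For a sequence $(k_i)$ write $q_i=|k_i|$ and $B_i=B(k_i)$. A sequence of strong resonances is *sparse* if $q_1\ge2$ and $q_{i+1}\ge B_i^8$. It then satisfies $q_{i+1}\ge q_i^4$ and $B_{i+1}\ge B_i^4$. We say that $\omega$ has *isolated resonances* $(k_i)$ if this sequence is sparse and all but finitely many strong resonances are integer multiples of its terms.

**Condition (N)** for a sequence $(k_i)$. For every $R>0$ there are $i_0$ and bodies $R\mathbb B\supset L_{i_0}\supset L_{i_0+1}\supset\cdots$ with
$$h_{L_{i-1}}(k_i)-h_{L_i}(k_i)\ge B_i\qquad(i>i_0).\tag{1}$$

**Theorem B.**

(a) If (D) holds, then $\omega$ is linearizing and Kolmogorov's theorem holds for $\omega$.

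(b) If $\omega$ is linearizing, then every sparse sequence satisfies (N).

(c) If $\omega$ has isolated resonances $(k_i)$, then: $\omega$ is linearizing $\iff$ (D) holds $\iff$ $(k_i)$ satisfies (N).

**Theorem C.** For every $n\ge2$ there is a nonresonant $\lambda\in(S^1)^n$ such that every holomorphic germ with linear part $\operatorname{diag}(\lambda)$ is holomorphically linearizable, although
$$\limsup_{k\in\mathbb N^n,\ |k|\to\infty}\ \frac1{|k|}\log\frac1{|\lambda^k-\lambda_1|}>0.$$
Thus the terms of the Bruno series of $\lambda$ do not even tend to zero.

I do not prove that (D) is necessary when the resonances are not isolated. I also prove no converse in the Hamiltonian or Siegel settings.

### Method and credit

Our use of weights resembles an idea of Pöschel [P1]: instead of imposing a small divisor condition, absorb the divisors into a weight on multi-indices that is compatible with products and composition. His weights grow with $|k|$ at the cost of regularity. We use weights such as $e^{h_K(k)}$, which depend on the direction of $k$. They absorb the divisors while staying in the analytic class.

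I claim no priority for direction-dependent loss of analyticity on the torus, which to my knowledge first appears in [AC]. The counterexamples follow the strategy of Yoccoz's inverse renormalization. His use of one-variable uniformization is replaced by a Cartan-type splitting lemma (compare [F]).

**Notation.** Put
$$U(K,r)=\{z\in\mathbb C^d/2\pi\mathbb Z^d:\operatorname{dist}(\operatorname{Im}z,K)<r\}.$$
A holomorphic map is *real* if it commutes with complex conjugation. The mean of $f$ over $\mathbb T^d$ is $\langle f\rangle$.

## 2. Proof of Theorem B(a)

Fix $0<s'<s$. Take bodies as in (D) with $20K_j\subset\frac{s-s'}2\mathbb B$. We may increase $j_0$ at will. Put
$$r_j=s'+\frac{s-s'}{2j},\qquad U_j=U(20K_j,r_j),\qquad \varepsilon_j=e^{-20T_j},\qquad\sigma_j=\frac{r_j-r_{j+1}}{10}.$$
Each $U_j$ lies between the strips of widths $s'$ and $s$. The symbol $\lesssim$ allows a factor $Cj^C$, with $C$ independent of $j$ and $j_0$. A Cauchy estimate with loss $\sigma_j$ costs such a factor.

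At step $j$, let $\Pi$ be the projection onto the Fourier modes in $\mathcal R_j$, and put
$$\mathcal Lf=\sum_{k\notin\mathcal R_j\cup\{0\}}\frac{f_k}{ik\cdot\omega}e^{ik\cdot z},\qquad\text{so that}\quad\partial_\omega\mathcal Lf=f-\langle f\rangle-\Pi f.$$
If $|f|\le1$ on $U(20K_j,r)$, then $|f_k|\le e^{-20h_{K_j}(k)-r|k|}$. Hence, using (D) for the second estimate,
$$|\mathcal Lf|\lesssim e^{T_j}\ \text{ on }U(20K_j,r-\sigma_j),\qquad|\Pi f|\lesssim\varepsilon_j\ \text{ on }U(20K_{j+1},r-\sigma_j).\tag{2}$$

**Vector fields.** Suppose $X=\omega+P$, with $|P|\le\varepsilon_j$ on $U_j$ and with $\omega$ in the rotation set. Put $u=\mathcal LP$ and $\Phi_j=\mathrm{id}+u$. Then $\Phi_j(U_{j+1})\subset U_j$, and
$$\Phi_j^*X-\omega=(1+Du)^{-1}\big(\langle P\rangle+\Pi P+P\circ\Phi_j-P\big)=\langle P\rangle+P'.$$
By (2), $|P'|\lesssim e^{T_j}\varepsilon_j^2$ on $U_{j+1}$. Since $\omega$ is in the rotation set of $\Phi_j^*X$, we have $|\langle P\rangle|\le\sup|P'|$. For large $j_0$ the new perturbation is therefore at most $\varepsilon_{j+1}=e^{-30T_j}$.

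The $C^1$ norms of $\Phi_j-\mathrm{id}$ are summable, and their sum tends to zero as $j_0\to\infty$. So $\Phi_{j_0}\circ\Phi_{j_0+1}\circ\cdots$ converges on the strip of width $s'$ to the required conjugacy.

**Hamiltonians.** Take $s'=s/2$ and $W_j=U_j\times\{|I|<r_j\}$. Suppose that on $W_j$
$$H=\mathrm{const}+a(\theta)+(\omega+b(\theta))\cdot I+\tfrac12Q(\theta)I\cdot I+O(|I|^3),$$
with $\langle a\rangle=0$ and $|a|,|b|\le\varepsilon_j$. Suppose also that $H$ lies in a fixed small neighbourhood of $H_0$, so that $\langle Q\rangle^{-1}$ is uniformly bounded. Define
$$u=\mathcal La,\qquad g=b-Q(\nabla u+\xi),\qquad v=\mathcal Lg,$$
where $\xi\in\mathbb R^d$ is determined by $\langle g\rangle=0$. By (2), $u,\xi,g$ are $\lesssim e^{T_j}\varepsilon_j$, and $v\lesssim e^{2T_j}\varepsilon_j$. The map
$$\Phi_j(\theta,I)=\big(\theta+v,\ (1+Dv)^{-\mathsf T}(I-\nabla u-\xi)\big)$$
is symplectic and sends $W_{j+1}$ into $W_j$. By Taylor's formula, the part of $H\circ\Phi_j$ of order at most one in $I$ is
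$$\mathrm{const}+\omega\cdot I+(a-\partial_\omega u)+(g-\partial_\omega v)\cdot I,$$
up to a quadratic error $\lesssim e^{4T_j}\varepsilon_j^2$. The two brackets equal $\Pi a$ and $\Pi g$, which are $\lesssim e^{T_j}\varepsilon_j^2$ on $U_{j+1}$. So the new $a$ and $b$ are at most $\varepsilon_{j+1}$.

Moreover $|H\circ\Phi_j-H|\lesssim e^{2T_j}\varepsilon_j$. These bounds have small sum, so the Hamiltonians stay near $H_0$. The compositions converge as before and transform $H$ into $\mathrm{const}+\omega\cdot I+O(|I|^2)$. ∎

## 3. Gluing

We use Hörmander's theorem [H, Theorem 2.2.3]. On a bounded pseudoconvex domain in $\mathbb C^d$, every $\bar\partial$-closed $(0,1)$-form $f\in L^2$ equals $\bar\partial u$ for some $u$ with $\|u\|_{L^2}\le C\|f\|_{L^2}$. The constant depends only on the diameter. Through the coordinates $e^{iz_j}$, this applies to $U(K,t)$ for $K\subset S\mathbb B$ and $t\le1$, with $C=C(d,S)$.

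**Lemma 1.** Let $K\subset S\mathbb B$ be a body, and let $\delta>0$ be small in terms of $d$ and $S$. Let $F:U(K,2\delta)\to\mathbb R$ be 1-Lipschitz with $F(\bar z)=F(z)$. Put
$$V_t^-=U(K,t)\cap\{F<t\},\qquad V_t^+=U(K,t)\cap\{F>-t\},\qquad V_t=V_t^-\cap V_t^+.$$
Let $\psi$ be real holomorphic on $V_{2\delta}$, with $|\psi-\mathrm{id}|\le\varepsilon\le\delta^{2d+6}$. Then there are real holomorphic maps $\varphi_\pm$ on $V_\delta^\pm$, within $\sqrt\varepsilon$ of the identity in $C^1$, such that $\varphi_-=\psi\circ\varphi_+$ on $V_\delta$.

*Proof.* The $\sigma$-neighbourhood of $V_{t-\sigma}^\pm$ lies in $V_t^\pm$. Suppose $\psi=\mathrm{id}+g$, with $|g|\le\varepsilon$ on $V_t$ and $t\in[\delta,2\delta]$.

Let $\chi$ be a cutoff function of $F$, equal to $0$ where $F\le-\delta/2$ and to $1$ where $F\ge\delta/2$. Extend the closed form $g\,\bar\partial\chi$ by zero, and solve $\bar\partial u=g\,\bar\partial\chi$ on $U(K,t)$ with $\|u\|_{L^2}\le C\varepsilon/\delta$. Then
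$$g_-=\chi g-u,\qquad g_+=(\chi-1)g-u$$
are holomorphic on $V_t^-$ and $V_t^+$ respectively, and $g_--g_+=g$. Averaging with their reflections makes them real. For $\sigma\le\delta$, the mean value inequality gives $|g_\pm|\le C\sigma^{-d-1}\varepsilon$ on $V_{t-\sigma}^\pm$.

Put $\vartheta=C\sigma^{-d-2}\varepsilon$ with $C$ large, and assume $\vartheta\le1/2$. The $C^1$ norms of $g_\pm$ on $V^\pm_{t-2\sigma}$ are at most $\vartheta$. Also
$$\psi\circ(\mathrm{id}+g_+)=\mathrm{id}+g_-+\big(g\circ(\mathrm{id}+g_+)-g\big).$$
Hence $\psi'=(\mathrm{id}+g_-)^{-1}\circ\psi\circ(\mathrm{id}+g_+)$, formed with the local inverse, is defined on $V_{t-3\sigma}$ and satisfies $|\psi'-\mathrm{id}|\le\vartheta\varepsilon$.

Iterate from $t=2\delta$ with $\sigma_m=2^{-m}\delta/6$. The total loss in $t$ is $\delta$. We have $\vartheta_0\le C'\delta\sqrt\varepsilon$ and $\vartheta_{m+1}\le2^{d+2}\vartheta_m^2$, so $\sum\vartheta_m\le\sqrt\varepsilon/10$. The compositions of the successive maps $\mathrm{id}+g_\pm$ therefore converge to maps $\varphi_\pm$ with the stated properties. ∎

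The next lemma says that a field defined on a tube with two caps removed is conjugate to a field defined on the whole tube.

**Lemma 2.** Let $K\subset S\mathbb B$ be a body. Let $k$ be a strong resonance with $q=|k|$ large in terms of $\omega$ and $S$, and put $B=B(k)$. Let $c\in\mathbb R$ and $v\in\mathbb R^d$ satisfy
$$c\ge\max\big(4\sqrt q,\ h_K(k)-B/2\big),\qquad k\cdot v=1,\qquad|v|\le2/q.$$
Let $\pi:\mathbb R^d\to\mathbb R^d$ fix the slab $\{|k\cdot y|\le c\}$ and project every other point along $v$ onto the nearer boundary hyperplane. **Assume $\pi(K)\subset K$**, so that $\pi(K)=K^\flat:=K\cap\{|k\cdot y|\le c\}$. Put $\rho=e^{-c}$ and
$$Z(w)=\omega+(k\cdot\omega)\,\frac{2\rho\,(\cos(k\cdot w)+\rho)}{1-\rho^2}\,v.\tag{3}$$

Let $Y$ be a real holomorphic field on $U(K^\flat,10/q)$ with $|Y-\omega|\le e^{-B^3}$. Then there is a real holomorphic field $X$ on $U(K,e^{-3B})$ such that:

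1. $|X-Z|\le e^{-B^3/3}$ and $|X-\omega|\le e^{-B/2}$.
2. $X=\Xi^*Y$ on $\mathbb T^d$, for an analytic diffeomorphism $\Xi$ homotopic to the identity.
3. If $r\mathbb B\subset K$ and $0<r\le c/q-q^{-1/2}$, then $\Xi-\mathrm{id}$ is holomorphic on the strip of width $r$, with $C^1$ norm at most $1/q$.

*Proof.* **The model.** Put $\ell=k\cdot\omega$, $x=\rho e^{ik\cdot w}$ and $\tilde x=\rho e^{-ik\cdot w}$. Then $x\tilde x=\rho^2$, and $|x|,|\tilde x|\le e^{B/2+1}$ on $U(K,1/q)$. In particular $|Z-\omega|\le Ce^{-B/2}/q$ there. On
$$E=U(K,1/q)\cap\{\operatorname{Re}x>-0.6,\ \operatorname{Re}\tilde x>-0.6\}$$
define the real holomorphic map
$$G(w)=w+iv\,\big(\operatorname{Log}(1+x)-\operatorname{Log}(1+\tilde x)\big).$$
Direct computation gives
$$DG^{-1}=1+\frac{x+\tilde x+2\rho^2}{1-\rho^2}\,vk^{\mathsf T},\qquad G^*\omega=Z,\qquad\rho e^{ik\cdot G}=\frac{x+\rho^2}{1+x}.\tag{4}$$
On $E$ we have $|DG^{-1}|\le Ce^{B/2}$ and $|D^2G|\le Cq$.

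Also on $E$, $\log|1+x|$ differs from $\log^+|x|$ by at most $1$, and likewise for $\tilde x$. Therefore $|\operatorname{Im}G(w)-\pi(\operatorname{Im}w)|\le4/q$. Since $\pi$ is 3-Lipschitz,
$$G(E)\subset U(K^\flat,7/q).\tag{5}$$
So $G^*Y$ is defined on $E$, and $|G^*Y-Z|\le Ce^{B/2-B^3}$.

**The overlap.** Put $\kappa=(1+\rho^2)/2$, $\delta=e^{-3B}$ and
$$F=-e^{-B}\big(\kappa+\min(\operatorname{Re}x,\operatorname{Re}\tilde x)\big).$$
Since $q\le B^2$, this function is 1-Lipschitz on $U(K,1/q)$. In the notation of Lemma 1, the $e^{-B}$-neighbourhood of $V^-_{2\delta}$ lies in $E$.

Because $x\tilde x=\rho^2$ is small, $V_{2\delta}$ is the disjoint union of two conjugate open sets. On one of them $|\operatorname{Re}x+\kappa|<2e^{-2B}$. There put
$$\tau=\frac{\operatorname{Log}(-x-\rho^2)-\operatorname{Log}(1+x)}{i\ell}.$$
The two arguments have opposite imaginary parts, and their real parts are $\frac{1-\rho^2}2+O(e^{-2B})$. Hence $|\tau|\le4e^B$ and $|\operatorname{Im}\tau|\le Ce^{-B}$. By (4), the derivative of $\tau$ along $Z$ is $1$, so $G-\tau\omega$ is a first integral of $Z$.

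Let $\Psi(w)$ be the point reached from $G(w)-\tau(w)\omega$ by flowing along $Y$ for the complex time $\tau(w)$, following the straight segment from $0$ to $\tau(w)$. By (5), the corresponding path of the constant field $\omega$ stays in $U(K^\flat,8/q)$. The path of $Y$ deviates from it by at most $4e^{B-B^3}$. So $\Psi$ is well defined and holomorphic, and
$$|\Psi-G|\le4e^{B-B^3},\qquad D\Psi\cdot Z=Y\circ\Psi.$$

By the bounds on $DG^{-1}$ and $D^2G$, the inverse function theorem applies on balls of radius $e^{-B}$. It gives a holomorphic $\psi$ with $G\circ\psi=\Psi$ and $|\psi-\mathrm{id}|\le e^{2B-B^3}$. Define $\psi$ on the conjugate set by reflection. Then
$$D\psi\cdot Z=(G^*Y)\circ\psi\quad\text{on }V_{2\delta}.$$

**The new field.** Lemma 1 gives $\varphi_-=\psi\circ\varphi_+$, with $\varphi_\pm$ within $e^{B-B^3/2}$ of the identity in $C^1$. Define
$$X=\varphi_-^*G^*Y\ \text{ on }V_\delta^-,\qquad X=\varphi_+^*Z\ \text{ on }V_\delta^+.$$
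The two definitions agree on $V_\delta$, and statement 1 follows from the estimates above.

Put $\Xi=G\circ\varphi_-$. On $\mathbb T^d$, and on any strip as in statement 3, we have $|x|,|\tilde x|\le e^{-\sqrt q}$. These sets therefore lie in $V_\delta^-$, and on them $\Xi-\mathrm{id}$ has $C^1$ norm $O(e^{-\sqrt q})$. This proves statements 2 and 3. ∎

## 4. Necessity

Fix $0\le a<s$. Let $(k_i)$ be sparse, with $q_1$ large in terms of $\omega$ and $s$. Let $f_i\in[a,2s]$ tend to $a$. Starting from $K_0=s\mathbb B$, define
$$c_i=\max\big(h_{K_{i-1}}(k_i)-B_i/2,\ \ f_iq_i+4\sqrt{q_i}\big),\tag{6}$$
$$K_i=\big(K_{i-1}\cap\{|k_i\cdot y|\le c_i\}\big)+\frac{10}{q_i}\mathbb B.$$
Since $q_1$ is large, all $K_i$ lie in $1.01s\,\mathbb B$.

**Proposition 3.** Suppose that for every $i$ there is $v_i$ such that $K_{i-1},k_i,c_i,v_i$ satisfy the hypotheses of Lemma 2. Then at least one of the following holds.

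(I) There are $i_0$ and bodies $3s\mathbb B\supset L_{i_0}\supset L_{i_0+1}\supset\cdots$ satisfying (1).

(II) There is a real-analytic field $X$ with $\|X-\omega\|_s\le e^{-B_1/2}$ and rotation set $\{\omega\}$. It has no invariant probability density that is holomorphic and bounded on a strip of width $r_0\le s$ with $0.99\,r_0>a$.

*Proof.* Suppose the first entry in (6) is the maximum for all large $i$. Then the bodies
$$L_i=2\Big(K_i+\sum_{j>i}\frac{10}{q_j}\,\mathbb B\Big)$$
are nested and satisfy (1) for large $i$. This is (I). From now on assume that the second entry is the maximum infinitely often.

**Construction.** For each $M$, start from $X_M=\omega$ and apply Lemma 2 for $i=M,M-1,\dots,1$. This is possible because $e^{-B_{i+1}/2}\le e^{-B_i^3}$. We obtain fields $X_{i-1}=\Xi_i^*X_i$.

The domains and bounds do not depend on $M$. By Montel's theorem and a diagonal argument, we get infinite sequences $X_i$ and $\Xi_i$ satisfying the conclusions of Lemma 2. Put $X=X_0$. The fields $X_i$ have a common rotation set and tend to $\omega$ on $\mathbb T^d$, so this set is $\{\omega\}$.

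**Transport of densities.** Suppose $X$ has a density $m_0$ of the kind excluded in (II). Let $m_i$ be its push-forward by $\Xi_i\circ\dots\circ\Xi_1$, which is invariant for $X_i$. Put
$$a_i=c_i/q_i\le3s,\qquad r_i=(1-1/q_i)\min\big(r_{i-1},\ a_i-q_i^{-1/2}\big).$$
By induction, $r_i\mathbb B\subset K_i$.

If $\Xi$ is real and $|D\Xi-1|\le1/q$ on a strip of width $r$, then $|\operatorname{Im}(\Xi(w)-w)|\le|\operatorname{Im}w|/q$. By the contraction principle, $\Xi$ has a holomorphic inverse on the strip of width $(1-1/q)r$. Statement 3 of Lemma 2 therefore shows that $m_i$ is holomorphic on the strip of width $r_i$. It is bounded there by $\|m_0\|_{r_0}\prod_j(1-1/q_j)^{-d}$, uniformly in $i$.

Since $\prod_{l\ge j}(1-1/q_l)\ge1-2/q_j$, we also have
$$r_{i-1}\ge\min\Big(0.99\,r_0,\ \min_{j<i}\big(a_j-2q_j^{-1/2}\big)\Big).\tag{7}$$

**Contradiction.** The numbers $a_i'=a_i-3q_i^{-1/2}$ all exceed $a$, and $\liminf a_i'=a$. So there are infinitely many $i$ with $a_i'<a_j'$ for all $j<i$, and $a_i\to a$ along these indices. For such $i$ and $j<i$,
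$$a_i+q_i^{-1/2}<a_j-3q_j^{-1/2}+4q_i^{-1/2}\le a_j-2q_j^{-1/2}.$$
For large such $i$, (7) gives $r_{i-1}\ge a_i+q_i^{-1/2}$. Hence
$$\Big|\int\cos(k_i\cdot w)\,m_{i-1}\,dw\Big|\le Ce^{-c_i-\sqrt{q_i}}.\tag{8}$$

On the other hand, $\int X_{i-1}m_{i-1}\,dw=\omega$. Take the scalar product with $k_i$, and use (3) and statement 1 of Lemma 2:
$$\Big|\int\cos(k_i\cdot w)\,m_{i-1}\,dw+e^{-c_i}\Big|\le q_i\,e^{B_i+c_i-B_i^3/3}\le\tfrac12e^{-c_i}.$$
The last inequality holds because $c_i\le3sq_i\le3sB_i^2$. This contradicts (8). ∎

### Proof of Theorem B(b)

Fix $s>0$, and discard finitely many terms of the sparse sequence. Take $a=f_i=0.9s$ and $v_i=k_i/q_i^2$. Then $0.9s\,\mathbb B\subset K_i\subset1.01s\,\mathbb B$ for all $i$.

Let $y\in K_{i-1}$ with $|k_i\cdot y|>c_i$, and let $y'$ be its orthogonal projection to $k_i^\perp$. Then $|y'|\le s\sqrt{1.01^2-0.9^2}<0.9s$, so $y'\in K_{i-1}$. The point $\pi(y)$ lies on the segment $[y,y']$, hence in $K_{i-1}$. So Proposition 3 applies.

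If enough terms were discarded, the field in (II) would be linearized by a map $\Phi$ close to the identity on the strip of width $0.99s$. Its invariant density, proportional to $\det D(\Phi^{-1})$, would be holomorphic and bounded on the strip of width $0.95s$. This contradicts (II). So (I) holds for every $s>0$, which is (N). ∎

### Proof of Theorem A(a)

**Step 1: a sparse sequence.** Let $k_1$ be a shortest vector with $B(k)\ge1$, and let $k_{i+1}$ be a shortest vector with $B(k)\ge2B_i$. The lengths $q_i$ are nondecreasing and unbounded. If $q_i\le2^\nu<q_{i+1}$, then $b_\nu\le2^{1-\nu}B_i$. Therefore
$$\sum_i(B_i/q_i)^{d/2}=\infty.\tag{9}$$

By Cramer's rule and Hadamard's inequality, $k_i,\dots,k_{i+d}$ satisfy a nontrivial integer relation with coefficients bounded by $q_{i+d}^d$. Take its scalar product with $\omega$, and let $j$ be the first index with a nonzero coefficient. Then $e^{-B_j}\le d\,q_{i+d}^d\,e^{-2B_j}$, so
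$$q_{i+d}^d\ge e^{B_i}/d.$$
In particular $\sum q_i^{-1/2}<\infty$, so we may discard all terms with $B_i<\sqrt{q_i}$ and keep (9). Next keep only a suitable residue class of the original indices modulo $d$, and discard finitely many terms. This leaves a sparse sequence satisfying (9).

By compactness there is a unit vector $u$ such that the terms with $k_i/q_i$ in any given neighbourhood of $u$ have divergent sum. Choose successive finite blocks, each of sum at least $1$, in shrinking neighbourhoods. We may thus assume in addition that $k_i/q_i\to u$, that $k_i\cdot u\ge q_i/2$, and that $q_1$ is as large as we wish.

**Step 2: Proposition 3 applies.** Write $y^\perp=y-(y\cdot u)u$. Take
$$a=0,\qquad f_i=2s|k_i^\perp|/q_i,\qquad v_i=u/(k_i\cdot u).$$
For $y\in K_{i-1}$ we have $|k_i\cdot y^\perp|\le2s|k_i^\perp|\le c_i$. It follows by induction that every $K_i$ is stable under $y\mapsto y^\perp$. It also follows that $\pi(y)\in[y,y^\perp]\subset K_{i-1}$.

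**Step 3: (I) is impossible.** Suppose (I) holds. Let $P$ be the orthogonal projection onto $\omega^\perp\cong\mathbb R^{d-1}$, and let $\mathbb B'$ be the unit ball of this space. Since $|k_i-Pk_i|\to0$, (1) gives, for large $i$,
$$h_{PL_{i-1}}(u_i)-h_{PL_i}(u_i)\ge t_i:=\min\Big(1,\frac{B_i}{2q_i}\Big),\qquad u_i=\frac{Pk_i}{|Pk_i|}.$$
Consider the unit ball centred at a point of $PL_{i-1}$ that maximizes $u_i\cdot y$. Its open cap of height $t_i$ in the direction $u_i$ lies in
$$(PL_{i-1}+\mathbb B')\setminus(PL_i+\mathbb B').$$
This cap has $(d-1)$-dimensional volume at least $c(d)\,t_i^{d/2}$. The displayed sets are pairwise disjoint and lie in a bounded set. So $\sum t_i^{d/2}<\infty$, contradicting (9).

Thus (II) holds with $a=0$. The field $X$ has no analytic invariant probability density, so it is not analytically conjugate to a constant field. ∎

## 5. Isolated resonances and sharpness

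### Proof of Theorem B(c)

It remains to show that (N) implies (D). Given $R$, take bodies $L_i\subset\frac R6\mathbb B$ as in (N). For large $j$, let $i(j)$ be the least $i$ with $B_i\ge T_j$.

Every $k\in\mathcal R_j$ either is a multiple of $k_{i(j)}$ or satisfies $|k|\ge T_j^2$. Indeed, if $k$ is not strong, then $\sqrt{|k|}>B(k)>T_j$. If $k$ is strong, it is a multiple of some $k_i$ with $i\ge i(j)$. For $i>i(j)$, sparseness gives $|k|\ge T_j^8$.

With $i=i(j)$, put
$$\theta_j=\frac1{3B_i}\sum_{l<j,\ i(l)=i}T_l,\qquad K_j=\Big(\sum_{l\ge j}T_l^{-1}\Big)\mathbb B+3\big((1-\theta_j)L_{i-1}+\theta_jL_i\big).$$
Since $\sum_{l\le j}T_l\le3T_j\le3B_i$, we have $\theta_j+T_j/(3B_i)\le1$. Both summands of $K_j$ decrease with $j$, and $K_j\subset R\mathbb B$ for large $j$.

From $j$ to $j+1$, the support function of the first summand drops by at least $T_j$ at every $k$ with $|k|\ge T_j^2$. By (1), that of the second drops by at least $T_j$ at every nonzero multiple of $k_{i(j)}$. This is (D). ∎

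### Prescribing resonances

Write $\|t\|$ for the distance from $t\in\mathbb R$ to $\mathbb Z$.

**Lemma 4.** Let $n\ge2$, let $\mathcal S_i\subset\mathbb Z^n$ be infinite sets of primitive vectors, and let $\beta_i>0$. There are $\gamma>0$, $\alpha\in[0,1]^n$ and $p_i\in\mathcal S_i$ such that, with $\epsilon_i=e^{-\beta_i|p_i|}$:

1. $\epsilon_i\le\|p_i\cdot\alpha\|\le2\epsilon_i$ for all $i$.
2. $\|p\cdot\alpha\|\ge\gamma|p|^{-n-1}$ for every $p\ne0$ outside the sets $\mathcal X_i=\{mp_i:0<|m|\le1/(4\epsilon_i)\}$.

Each $p_i$ can be taken as long as we wish, given its predecessors.

Note that statement 1 implies $\|p\cdot\alpha\|\ge\epsilon_i$ on $\mathcal X_i$. In particular $(\alpha,1)$ has rationally independent components.

*Proof.* Let $G_i\subset\mathbb R^n/\mathbb Z^n$ be the closed set on which statement 1 holds up to index $i$, and the inequality in statement 2 holds for all nonzero $p\notin\mathcal X_1\cup\dots\cup\mathcal X_i$. For small $\gamma$, the set $G_0$ has positive measure.

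Suppose $G_{i-1}$ has measure $g>0$. Choose $N$ larger than the lengths of all vectors in the earlier sets $\mathcal X_j$, and such that $\sum_{|p|>N}10\gamma|p|^{-n-1}<g/2$. Let $G'\supset G_{i-1}$ be the set defined by the finitely many conditions with $|p|\le N$. Its boundary has measure zero.

For a candidate $p_i$, let $\mu$ be normalized Lebesgue measure on $\{p_i\cdot\alpha\in[\epsilon_i,2\epsilon_i]+\mathbb Z\}$. Its Fourier coefficients vanish off $\mathbb Zp_i$. So $\mu$ tends weakly to Lebesgue measure as $|p_i|\to\infty$, and $\mu(G')>g/2$ for long $p_i$.

If $p\notin\mathbb Zp_i$, then $p\cdot\alpha$ is uniformly distributed modulo $1$ under $\mu$, because $p_i$ is primitive. If $p=mp_i$ with $|m|>1/(4\epsilon_i)$, then $p\cdot\alpha$ is uniform on an interval of length at least $1/4$, so its density modulo $1$ is at most $5$. In both cases the inequality in statement 2 fails with probability at most $10\gamma|p|^{-n-1}$. Thus $\mu(G_i)>0$, and $G_i$ has positive measure.

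Finally choose $\alpha_i\in G_i$. Any limit point of this sequence satisfies all the conditions. ∎

### Proof of Theorem A(b)

Let $n=d-1\ge2$. For large $m$ put $\delta_m=(\sqrt m\log m)^{-1}$, so that $\sum\delta_m^2<\infty$. In *round* $m$, choose $\asymp\delta_m^{1-n}$ lines through the origin of $\mathbb R^n$ with pairwise angles at least $3\delta_m$. List the lines of all rounds consecutively.

If the $i$-th line belongs to round $m$, let $\mathcal S_i$ be the set of primitive vectors at angle less than $\delta_m$ from it, and put $\beta_i=\delta_m^2/\log m$. Apply Lemma 4. Put $\omega=(\alpha,1)$, and choose $k_i=(p_i,l_i)$ with $|k_i\cdot\omega|=\|p_i\cdot\alpha\|$. Then
$$\beta_i|p_i|-\log2\le B_i\le\beta_i|p_i|.$$
If the $p_i$ grow fast enough, $(k_i)$ is sparse.

By Lemma 4, every long strong resonance $k=(p,l)$ has $p=m'p_i\in\mathcal X_i$ for some $i$. Since $|m'k_i\cdot\omega|\le1/2$, it follows that $k=m'k_i$. So $\omega$ has isolated resonances $(k_i)$.

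We verify (N). Given $R$, start at a late round $m_1$ and put $R_m=R\prod_{m_1\le l<m}\cos\delta_l$, so that $R_m\ge R/2$. Write $\hat p=p/|p|$, and let $\mathbb B^n$ be the unit ball of $\mathbb R^n$. For $i$ in round $m$, define in $\mathbb R^n\times\{0\}$
$$L_i=\operatorname{conv}\Big(R_{m+1}\mathbb B^n\cup\{\pm R_m\hat p_j:\ j>i,\ j\text{ in round }m\}\Big).$$
These bodies are nested, and $h_{L_{i-1}}(\hat p_i)=R_m$. The lines $\mathbb Rp_j$ of round $m$ make angles at least $\delta_m$ with one another, so $h_{L_i}(\hat p_i)\le R_m\cos\delta_m$. For large $m_1$ the difference is at least $R\delta_m^2/6\ge\beta_i$. This proves (N).

By Theorem B, $\omega$ is linearizing and Kolmogorov's theorem holds for it. Finally, $b_\nu\ge c\beta_i$ for $\nu=\lceil\log_2q_i\rceil$, with $c>0$ fixed, and these values of $\nu$ are distinct. Therefore
$$\sum_\nu b_\nu^r\ge c'\sum_m\frac{\delta_m^{\,2r-n+1}}{(\log m)^r}.$$
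The last series diverges when $2r-n+1<2$, that is, when $r<d/2$. ∎

## 6. Proof of Theorem C

Apply Lemma 4 with $\beta_i=1/2$ and $\mathcal S_i=\{Ne_1+2e_2:N\ge5\text{ odd}\}$. Write $p_i=N_ie_1+2e_2$, so that $\epsilon_i\ge e^{-N_i}$. Put $\lambda_j=e^{2\pi i\alpha_j}$. Then $\lambda$ is nonresonant, and the vectors $k=p_i+e_1$ give the positive upper limit in the theorem.

Write $\deg k=\sum k_j$. For $k\in\mathbb N^n$ with $\deg k\ge2$, put $D(k)=\min_j\|(k-e_j)\cdot\alpha\|$. Then $|\lambda^k-\lambda_j|\ge D(k)$ for all $j$.

**Majorants.** We use Siegel's majorants, as in [P1]. Rescale the germ so that its nonlinear Taylor coefficients have modulus at most $1$. By induction on the conjugacy equation, the coefficients of $z^k$ in the formal linearization are bounded by $\sigma_k\Delta_k$. Here $\sigma=\sum\sigma_kz^k$ is the convergent solution, vanishing at $0$, of
$$\sigma=z_1+\dots+z_n+\sum_{r\ge2}(n\sigma)^r,$$
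and
$$\Delta_{e_j}=1,\qquad\Delta_k=D(k)^{-1}\max_{\substack{k=k^{(1)}+\dots+k^{(r)}\\ r\ge2,\ k^{(a)}\neq0}}\ \prod_a\Delta_{k^{(a)}}.$$
It suffices to prove $\log\Delta_k\le C\deg k$.

Unfolding the recursion gives a rooted tree whose leaves are labelled by basis vectors. Every internal vertex $v$ has at least two children. If $k_v$ is the sum of the labels below $v$, then $\Delta_k=\prod_vD(k_v)^{-1}$.

For an integer $t\ge1$, call an internal vertex *$t$-marked* if $D(k_v)<e^{-t}/2$. Let $M_t$ be the number of $t$-marked vertices. There are fewer than $\deg k$ internal vertices, so
$$\log\Delta_k\le2\deg k+\sum_{t\ge1}M_t.\tag{10}$$

**Weights.** Put $A_t=\frac13(\gamma e^t)^{1/(n+1)}$. For integers $t\ge0$ and $x\in\mathbb N^n$, define
$$\phi_t(x)=\min(4x_1,\ t\,x_2)+\Big(\sum_{l=1}^tA_l^{-1}\Big)\deg x.$$
These functions are superadditive and nondecreasing in $t$. They satisfy $0\le\phi_t(x)\le C\deg x$, with $C$ independent of $t$.

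Let $\mathcal P_t$ be the partition of the leaves according to their nearest $t$-marked ancestor. Leaves without such an ancestor form one further block. Then $\mathcal P_t$ refines $\mathcal P_{t+1}$. Let $x_P$ be the sum of the labels in a block $P$, and put $S_t=\sum_{P\in\mathcal P_t}\phi_{t-1}(x_P)$. By superadditivity,
$$S_{t+1}-S_t\ge\sum_{P\in\mathcal P_t}\big(\phi_t(x_P)-\phi_{t-1}(x_P)\big).\tag{11}$$

The $t$-marked vertices form a forest, and at least half of them have at most one child in that forest. The block of such a vertex $v$ has sum $x=k_v$, or $x=k_v-k_{v'}$ if it has a child $v'$. In either case $x\ne0$. Take the near-resonance $k_v-e_j$ at $v$, and subtract the one at $v'$ if there is a child. This gives $p\in\mathbb Z^n$ with
$$\deg p\ge1,\qquad\|p\cdot\alpha\|<e^{-t},\qquad x-p=e_j\ \text{ or }\ e_j-e_{j'}.$$
We claim that $\phi_t(x)-\phi_{t-1}(x)\ge1$.

- Suppose $p$ lies in no $\mathcal X_i$. Then Lemma 4 gives $|p|\ge3A_t$. Hence $\deg x\ge|p|/3\ge A_t$, and the second term of $\phi_t$ gives the claim.
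- Suppose $p=mp_i\in\mathcal X_i$. Then $m\ge1$ and $t<N_i$. Also $1\le x_2\le3m$ and $4x_1\ge4(mN_i-1)\ge3mN_i\ge tx_2$. So the first term of $\phi_t$ increases by $x_2\ge1$.

By (11), $S_{t+1}-S_t\ge M_t/2$. Since $0\le S_t\le C\deg k$ for all $t$, we get $\sum M_t\le2C\deg k$. Together with (10), this shows that the formal linearization converges. ∎
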